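# On the classification of fine compactified Picard varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the fine modular degenerations of the Picard variety for one-parameter families of projective varieties of any dimension with seminormal special fibre. This includes semistable and semi-log-canonical degenerations. They correspond to the cellular sections of a polytopal complex over the tropical Picard torus, they always exist, and they are all Mumford models. For a semistable family we compute the complex from the dual complex, we show that all limit sheaves are Cohen–Macaulay, and we identify the smooth locus with the Néron model. In contrast with nodal curves, stability conditions do not give all modular degenerations in dimension two.

## Introduction

We study the following problem.

**Question.** A projective variety of any dimension degenerates in a one-parameter family. What are all the ways of degenerating its Picard variety as a fine moduli space of sheaves?

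For smooth curves degenerating to a nodal curve, this was solved by Pagani–Tommasi [PT] and Viviani [V]: the solutions correspond to V-stability conditions. We solve it in every dimension, in the following setting.

Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$, of any characteristic. A *degeneration* is a flat projective $R$-scheme $\mathcal X$ of relative dimension $n\ge1$ such that:

- $\mathcal X_K$ is geometrically normal and geometrically connected;
- the special fibre $X=\bigcup_{v\in V}X_v$ is reduced and seminormal.

Semistable families and KSBA stable families with normal generic fibre are examples.

The abelian variety $A=(\operatorname{Pic}^0_{\mathcal X_K})_{\rm red}$ lies in the algebraic space $\operatorname{Simp}$ of simple, torsion-free, rank-1 sheaves on the fibres [AK]. Let $\mathcal P$ be the normalization of its closure. A **fine compactified Picard variety** of $\mathcal X$ is a non-empty open subspace of $\mathcal P$ that is proper over $R$. By Zariski's Main Theorem, this is the same as a normal, proper, flat model of $A$ over which $A\to\operatorname{Simp}$ extends to a quasi-finite morphism. For nodal curves one recovers the smoothable fine compactified Jacobians of degree $0$.

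For curves there is an extensive theory, going back to Oda–Seshadri [OS], Caporaso [Ca] and Esteves [E]. The classification has recently been extended to non-fine and universal compactified Jacobians [FPV1, FPV2].

Much less is known when $n\geq 2$. Altman–Kleiman [AK] compactified the Picard scheme for integral fibres. Simpson's moduli space [S, L2] gives a coarse compactification, without describing its boundary. Chowdhury [Ch] selected limit line bundles on normal crossing fibres whose dual graph is a tree, and left the construction of a proper moduli space open. The logarithmic Picard group of [MW] is constructed for curves.

### The results

Trivializing line bundles along one section through each $X_v$ gives an extension $P$ of $A$ by the torus $\mathbb G_m^V/\mathbb G_m$. Its tropicalization is an affine bundle
$$\rho:\operatorname{Trop}(P)\longrightarrow\operatorname{Trop}(A)$$
over a compact real torus, with fibre $\mathbb R^V/\mathbb R$. Each rational point $c$ of $\operatorname{Trop}(P)$ determines a limit sheaf on $X$, with trivializations, up to the action of the framed Picard group.

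**Theorem A** (see Theorems 2.6 and 2.7). *Let $\mathcal X$ be a degeneration. There is a unique locally finite decomposition $\mathcal C$ of $\operatorname{Trop}(P)$ into rational polytopes such that the cell through each rational point is parallel to the cocharacter space of the stabilizer of its limit. Moreover:*

1. *Fine compactified Picard varieties are in bijection with the* **cellular sections** *of $\rho$, that is, the finite subcomplexes $\mathcal T\subset\mathcal C$ that map bijectively onto $\operatorname{Trop}(A)$.*
2. *Cellular sections exist.*
3. *The variety $\overline P(\mathcal T)$ attached to $\mathcal T$ has as formal completion the Mumford model of $A$ for the decomposition $\rho(\mathcal T)$.*

For the classical compactified Jacobians of nodal curves, part (3) is due to Christ–Payne–Shen [CPS]. We also show that the normalized closure of $A$ in Simpson's moduli space is a Mumford model (Corollary 2.8).

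Call $\mathcal X$ *semistable* if it is regular and $X$ is a reduced simple normal crossing divisor. Let $\Sigma$ be the dual complex of $X$, and let $D_e$ be the double divisor attached to an edge $e$. In this case the classification is explicit.

**Theorem B** (see Theorem 2.9 and Corollary 2.10). *Let $\mathcal X$ be semistable.*

1. *The map $\rho$ is $Z^1(\Sigma,\mathbb R)/\Lambda\to H^1(\Sigma,\mathbb R)/\Lambda$, for a lattice $\Lambda$ of integral harmonic cocycles. The complex $\mathcal C$ is cut out by the hyperplanes $c_e\in\mathbb Z$.*
2. *The torsion-free limits of points of $A$ are the sheaves $I_c\otimes L$, with $c\in Z^1(\Sigma,\mathbb Q)$ and $L\in\operatorname{Pic}^0(X)$. Here $I_c$ is an explicit line bundle on the partial normalization of $X$ along the $D_e$ with $c_e\notin\mathbb Z$. All these sheaves are maximal Cohen–Macaulay.*
3. *In every fine compactified Picard variety, the smooth locus is the locus of line bundles, and it is the Néron model of $A$.*
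4. *There are finitely many fine compactified Picard varieties up to twisting by vertical divisors.*

For $n=1$ the cells in (1) are the cubes of [OS]. The relation between $H^1(\Sigma)$ and the uniformization of $A$ is due to Hartl–Lütkebohmert [HL]. If $\operatorname{char}k=0$ and $H_1(\Sigma,\mathbb Z)$ is torsion-free, cellular sections also classify the proper open subspaces of the closure of $A$ before normalization (Proposition 2.11).

Finally, we compare cellular sections with stability conditions.

**Theorem C** (see Proposition 2.12 and Examples 2.13, 2.14).

1. *Let $\mathcal X$ be semistable. Every general V-stability condition of degree $0$ on a general curve section of $X$ defines a fine compactified Picard variety. It is projective if the condition is classical.*
2. *There is a semistable family of surfaces with a fine compactified Picard variety containing two non-isomorphic line bundles $I,I'$ on $X$ with $\operatorname{Hom}(I',I)\neq0$.*
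3. *For every $m\geq2$ there is a semistable family of surfaces with a projective fine compactified Picard variety whose special fibre has a component of multiplicity $m$.*

The variety in (2) does not come from a V-stability condition, nor from any notion of stability for which Schur's lemma holds. So the classification of [V] by inequalities does not extend to surfaces.

### Open questions

1. Can the cells of $\mathcal C$ be described explicitly for all semi-log-canonical fibres?
2. What is the classification when non-simple sheaves and good moduli spaces are allowed?

### Outline of the paper

Section 1 shows that equivariant models of semiabelian varieties come from polytopal complexes. Section 2 applies this to a space of framed sheaves, and then treats the semistable case and the examples.

## 1. Equivariant models and polytopal complexes

### 1.1. Notation on uniformization

Let $t$ be a uniformizer, with $\operatorname{val}(t)=1$. We write $K'$ for a finite extension of $K$, and $R'$ and $\overline R$ for the valuation rings of $K'$ and $\overline K$. A hat denotes $t$-adic completion. We often use that every $k$-point of a flat algebraic space locally of finite type over $R$ lifts to an $\overline R$-point.

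Fix a semiabelian scheme $G$ over $R$, with generic fibre $P$.

**Fact 1.1** (Raynaud; see [BL, BX]). *There are an extension $E$ of an abelian $R$-scheme by a split torus $T$ and an isomorphism $\hat E\cong\hat G$, which extends to a surjective étale homomorphism $q:E_K^{\rm an}\to P^{\rm an}$.*

*Let $N$ be the cocharacter lattice of $T$. The valuation on $T$ extends to a homomorphism $\operatorname{trop}:E(\overline K)\to N_{\mathbb Q}$ with kernel $E(\overline R)$. It maps $\ker q\subset E(K)$ isomorphically onto a subgroup $\Lambda\subset N$.*

*Every analytic homomorphism from a split torus to $P^{\rm an}$ lifts to an algebraic homomorphism to $T_K$.*

Thus $P(\overline K)/G(\overline R)=N_{\mathbb Q}/\Lambda$ and $P(K)/G(R)=N/\Lambda$. We put $\operatorname{Trop}(P)=N_{\mathbb R}/\Lambda$. It is compact if $P$ is an abelian variety.

### 1.2. Mumford models

A *complex* is a $\Lambda$-invariant set $\mathcal C$ of rational polytopes in $N_{\mathbb R}$, closed under faces, whose relative interiors are disjoint and cover $N_{\mathbb Q}$. A *subcomplex* is a $\Lambda$-invariant subset closed under faces. It is *finite* if it is finite modulo $\Lambda$, and its *support* is taken in $\operatorname{Trop}(P)$.

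A rational polytope $\sigma$ defines a normal toric $R$-scheme [KKMS, IV §3]
$$Z_\sigma=\operatorname{Spec}\bigoplus_{\chi\in X^*(T)}\{a\in K:\operatorname{val}(a)+\chi\geq0\text{ on }\sigma\}\,\chi .$$
Let $\mathfrak E_\sigma$ be the completion of $E\times^TZ_\sigma$. Its rigid generic fibre is $\operatorname{trop}^{-1}(\sigma)$, which is smooth and connected.

The orbits of its special fibre correspond to the faces $\tau$ of $\sigma$, reversing inclusions. A point specializes to the orbit of $\tau$ exactly when it tropicalizes to the relative interior $\tau^\circ$. The cocharacter space of the stabilizer of that orbit is the linear space parallel to $\tau$.

For a complex $\mathcal C$, the $\mathfrak E_\sigma$ glue to a formal scheme $\mathfrak E_{\mathcal C}$ on which $\Lambda$ acts freely. The quotient $\mathfrak E_{\mathcal C}/\Lambda$ is the *Mumford model* of $\mathcal C$ [M].

### 1.3. The structure theorem

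**Definition 1.2.** A *complete model* of $G$ is a normal separated algebraic space $M$, flat and locally of finite type over $R$, with a $G$-action extending translation on $M_K=P$, such that:

- $M(R')=P(K')$ for all $K'$;
- the stabilizers of $k$-points are affine.

The points of $P(\overline K)$ with tropicalization $c\in N_{\mathbb Q}$ specialize to a single orbit $O(c)\subset M_k$, and every orbit arises in this way. The reduced identity component of its stabilizer is a subtorus of $T_k$. Let $S(c)\subset T$ be its lift, and let $N(c)\subset N_{\mathbb R}$ be its cocharacter space.

**Definition 1.3.** A rational polytope is *adapted* if, at each of its rational points $c$, the space $N(c)$ is the linear space parallel to the smallest face containing $c$.

The next theorem is a semiabelian version of the classification of normal toric schemes. Related statements assume a polarization [A] or log smoothness [FM].

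**Theorem 1.4.** *Let $M$ be a complete model. The adapted polytopes form a complex $\mathcal C$, and $q$ extends to an equivariant isomorphism $\mathfrak E_{\mathcal C}/\Lambda\cong\hat M$.*

*In particular, the $G$-invariant open subspaces containing $P$ correspond to the subcomplexes, and the quasi-compact ones correspond to the finite subcomplexes.*

*Proof.* **Step 1: a polytope around each rational point.** Fix $c\in N_{\mathbb Q}$ and put $S=S(c)$. Choose a Galois extension $K'$ and $\tilde z\in T(K')$ with $\operatorname{trop}\tilde z=c$. Let $z=q(\tilde z)\in M(R')$, and let $y$ be its specialization.

A fixed point of a torus acting on a quasi-separated algebraic space locally of finite type over $k$ has an equivariant affine étale neighbourhood [AHR, Thm. 4.1]. Étale morphisms lift uniquely across nilpotent thickenings. We therefore get an $S$-equivariant étale map $\operatorname{Spf}\mathcal A\to\hat M$, and a lift of $z$ whose specialization is fixed by $S$.

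Choose topological generators $f_1,\dots,f_r$ of $\mathcal A$ that are homogeneous, of weights $\chi_i\in X^*(S)$. Set
$$\Pi=\{u\in N(c):\operatorname{val}f_i(z)+\langle\chi_i,u\rangle\geq0\text{ for all }i\},\qquad \mathcal B=R'[f_i(z)\chi_i]\subset R'[X^*(S)].$$
If $\chi_i\neq0$, then $f_i$ vanishes at the fixed point. Hence $0$ is an interior point of $\Pi$.

The orbit map of $z$ sends a function $f$ of weight $\chi$ to $f(z)\chi$. This element lies in $\mathcal B$, because $f$ is a limit of polynomials of weight $\chi$ in the $f_i$, and the weight spaces of $\mathcal B$ are closed. We obtain a finite $S$-equivariant map $\operatorname{Spf}\hat{\mathcal B}\to\operatorname{Spf}\mathcal A$.

We claim that $\Pi$ is bounded. Otherwise some non-zero cocharacter $u$ of $S$ satisfies $\langle\chi_i,u\rangle\geq0$ whenever $f_i(z)\neq0$. Then $\lim_{s\to0}u(s)\cdot1$ is an $R'$-point of $\operatorname{Spec}\mathcal B$ fixed by $u$. Its image in $M(R')=P(K')$ is fixed by the non-trivial group of translations $u(R'^*)$, which is absurd.

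**Step 2: a chart.** Let $\sigma=c+\Pi$, and let $Z$ be the $S$-toric scheme of $\Pi$ over $R'$. By Farkas' lemma, $Z$ is finite over $\operatorname{Spec}\mathcal B$. So $\hat Z\to\hat M$ is quasi-finite and $S$-equivariant.

Acting by $\hat E=\hat G$ gives a map $\hat E\times^{\hat S}\hat Z\to\hat M$. Translation by $\tilde z$ identifies its source with the chart $\mathfrak E'_\sigma$ of $\sigma$ over $R'$.

On affine open subsets this map algebraizes [B, Thm. 1.1], so it induces a rigid map $\operatorname{trop}^{-1}(\sigma)\to P^{\rm an}$. This rigid map agrees with $q$ on the open subset $\operatorname{trop}^{-1}(c)$. By the identity theorem it agrees with $q$ everywhere. Since $M$ is separated, the formal map is therefore Galois invariant. It descends to an equivariant map
$$\psi:\mathfrak E_\sigma=\mathfrak E'_\sigma/\operatorname{Gal}(K'/K)\longrightarrow\hat M$$
extending $q$.

**Step 3: the complex.** Let $c'$ be a rational point in the relative interior of a face $\tau$ of $\sigma$. The map $\psi$ sends the orbit of $\tau$ onto $O(c')$. So $y$ lies in the closure of $O(c')$, and $S(c')\subset S$.

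Since $\hat Z\to\hat M$ is quasi-finite, $S(c')$ is the reduced identity component of the stabilizer of the corresponding orbit of $Z$. Hence $N(c')$ is parallel to $\tau$, and $\sigma$ is adapted.

Faces and $\Lambda$-translates of adapted polytopes are adapted. Suppose that the relative interiors of two adapted polytopes meet. They meet at a rational point, so the two polytopes have the same affine span. Neither relative interior contains a rational boundary point of the other polytope, because $\dim N(\cdot)$ drops at such a point. So the polytopes coincide, and $\mathcal C$ is a complex.

**Step 4: the isomorphism.** The maps $\psi$ glue to a $\Lambda$-invariant surjection $\Psi:\mathfrak E_{\mathcal C}\to\hat M$. It is locally quasi-finite, because it preserves the dimensions of orbits.

Let $w$ be a closed point with image $y$. The map of completed local rings $\hat{\mathcal O}_y\to\hat{\mathcal O}_w$ is a finite map of normal domains of the same dimension. It is therefore injective, and surjective on $\overline R$-points.

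It is also injective on $\overline R$-points. Indeed, the points specializing to $w$ tropicalize into one open cell, which is disjoint from its non-trivial $\Lambda$-translates. The map is unramified after inverting $t$, since $q$ is étale. So it has degree one, and it is an isomorphism by normality.

Finally, suppose that $\Psi(w)=\Psi(w')=y$. An $\overline R$-point through $y$ lifts through both $w$ and $w'$, and the lifts differ by an element of $\ker q$. Hence $w'\in\Lambda w$. Thus $\Psi$ is étale and surjective, and its fibres are the $\Lambda$-orbits. ∎

We also need a form of the valuative criterion.

**Lemma 1.5.** *Let $U$ be a flat quasi-separated algebraic space of finite type over $R$, with $U_K$ proper. If $U(\overline R)\to U(\overline K)$ is bijective, then $U$ is proper.*

*Proof.* Let $f:U\to Y$ be first the diagonal and then, once separatedness is known, the structure map. By Nagata compactification [CLO], $f$ factors as a schematically dense open immersion $U\subset\overline U$ followed by a proper map. Then $\overline U$ is flat and $\overline U_K=U_K$.

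Lift a $k$-point of $\overline U$ to $\xi\in\overline U(\overline R)$. Its generic point extends to some $\xi'\in U(\overline R)$. The images of $\xi$ and $\xi'$ in $Y$ agree, since $Y(\overline R)\to Y(\overline K)$ is injective. Hence $\xi=\xi'$, and $\overline U=U$. ∎

## 2. Fine compactified Picard varieties

### 2.1. Notation on degenerations

Fix a degeneration $\mathcal X$ and an ample line bundle $H$. For each $v\in V$, fix a section $x_v$ through a point of $X_v$ that is smooth on $X$. Put $T_V=\mathbb G_m^V/\mathbb G_m$ and $N_V=\mathbb Z^V/\mathbb Z$.

If $Y$ is a union of components of $X$, we write $Y^c$ for the union of the others. We write $I_Y$ for the restriction of a sheaf $I$ to $Y$, modulo torsion.

An *extension* of a line bundle $L$ on $\mathcal X_{K'}$ is a flat sheaf on $\mathcal X_{R'}$ with generic fibre $L$ and torsion-free special fibre.

**Lemma 2.1.** *The extensions of $L$ form a torsor under the group $\mathbb Z^V$ of vertical Weil divisors of $\mathcal X_{R'}$. They are invertible along the $x_v$.*

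*Proof.* The scheme $\mathcal X_{R'}$ is normal, since its generic fibre is normal and its special fibre is reduced. A flat sheaf with generic fibre $L$ has torsion-free special fibre exactly when it is $S_2$. So the extensions are the reflexive extensions, and both claims follow. ∎

### 2.2. Framed sheaves

Consider flat families $F$ of torsion-free rank-1 sheaves that have the Hilbert polynomial of $\mathcal O_X$ and are invertible along the $x_v$. A *frame* is a trivialization of each $x_v^*F$, as in Raynaud's rigidified Picard functor [BLR, §8.1]. Framed sheaves form an algebraic stack $\operatorname{TF}^\square$, locally of finite type over $R$. The torus $T_V$ acts on it by rescaling frames.

**Lemma 2.2.** *The stack $\operatorname{TF}^\square$ is a separated algebraic space. A framed sheaf is simple if and only if its stabilizer in $T_V$ is finite.*

*Proof.* For two families over a scheme $W$, the functor $\operatorname{Hom}(F,F')$ is a linear scheme over $W$. Evaluation on the frames gives a linear map to $\mathbb A^V_W$. It is injective on fibres, hence a closed immersion.

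A frame-preserving homomorphism is injective on fibres, so it is an isomorphism because the Hilbert polynomials agree. Thus the isomorphism functor is the preimage of $(1,\dots,1)$, which is a closed subscheme of $W$.

The same evaluation embeds $\operatorname{End}(I)$ in $k^V$ as an algebra. So the stabilizer $\operatorname{Aut}(I)/k^*$ is a torus, and it is trivial exactly when $I$ is simple. ∎

Let $\operatorname{Pic}^\square\subset\operatorname{TF}^\square$ be the open subspace of fibrewise numerically trivial line bundles. It is a separated group scheme of finite type, and it acts on $\operatorname{TF}^\square$ by tensor product. Let $P\subset\operatorname{Pic}^\square_K$ be the preimage of $A$, and let $G_0=(\operatorname{Pic}^\square_k)^0_{\rm red}$.

**Lemma 2.3.** *There is a semiabelian scheme $G$ with $G_K=P$ and a homomorphism $G\to\operatorname{Pic}^\square$ inducing an isogeny $G_k\to G_0$. If $\operatorname{char}k=0$, this homomorphism is an immersion.*

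*Proof.* Since $X$ is seminormal, $\operatorname{Pic}(X\times\mathbb A^1)=\operatorname{Pic}(X)$ by [T]. Hence $G_0$ contains no $\mathbb G_a$, so it is semiabelian.

Let $G'$ be the closure of $P$ in $\operatorname{Pic}^\square$. Its group smoothening [BLR, §7.1] is smooth of finite type, with the same generic fibre and the same $R$-points. Let $G$ be its identity component. If $\operatorname{char}k=0$, then $G'$ is already smooth.

Let $\ell\neq\operatorname{char}k$ be a prime. Multiplication by $\ell$ is étale on $\operatorname{Pic}^\square$, so $G_0(k)[\ell^\infty]$ lifts to a divisible subgroup of $\operatorname{Pic}^\square(R)$. This subgroup lies in $G(R)$, which has finite index. Since $G_0(k)[\ell^\infty]$ is dense in $G_0$, the map $G_k\to G_0$ is surjective. It is an isogeny because $\dim G_k=\dim G'_k\leq\dim G_0$. ∎

The subspace $P$ is closed in $\operatorname{TF}^\square_K$, since $A$ is proper and the moduli space of torsion-free rank-1 sheaves on $\mathcal X_K$ is separated [AK]. Let $M$ be the normalization of its closure in $\operatorname{TF}^\square$. The smooth group $G$ acts on $M$. The map $M\to\operatorname{TF}^\square$ is finite, so it preserves the reduced identity components of stabilizers.

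**Proposition 2.4.** *The space $M$ is a complete model of $G$.*

*Proof.* By Lemma 2.1, a framed line bundle over $K'$ has exactly one extension in which the frame remains a frame. Hence $M(R')=P(K')$.

Suppose that $I\otimes L\cong I$ on $X$. Pulling back to the normalization $X^\nu$ and taking reflexive hulls shows that $L$ is trivial on $X^\nu$. The kernel of $\operatorname{Pic}_X\to\operatorname{Pic}_{X^\nu}$ is affine [SGA6, XII §1], so the stabilizers are affine. ∎

Let $\mathcal C$ be the complex of $M$. For a subcomplex $\mathcal T$, let $M_{\mathcal T}$ be the corresponding open subspace.

The quotient $G_A=G/T_V$ is a semiabelian scheme with generic fibre $A$, uniformized by $E/T_V$. This gives the map
$$\rho:N_{\mathbb R}/\Lambda\longrightarrow (N/N_V)_{\mathbb R}/\Lambda=\operatorname{Trop}(A),\qquad\text{with } N_{\mathbb R}=\Lambda_{\mathbb R}\oplus N_{V,\mathbb R}.$$

The frames on $L\in A(\overline K)$ form a $T_V(\overline K)$-torsor. Two of them give isomorphic extensions exactly when they differ by $T_V(\overline R)$. Tropicalization therefore gives a bijection
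$$\{\text{extensions of }L\text{ over }\overline R\}/\!\cong\ \ \longleftrightarrow\ \ \{\text{rational points of }\rho^{-1}(\operatorname{trop}L)\}.\tag{2.1}$$

Closure and normalization commute with smooth morphisms. Together with Lemma 2.1, this shows that the locus of simple sheaves in $M$ is a $T_V$-torsor over $\mathcal P$.

### 2.3. The classification

**Definition 2.5.** A *cellular section* is a finite subcomplex $\mathcal T\subset\mathcal C$ whose support maps bijectively onto $\operatorname{Trop}(A)$.

Since the cells are rational and $\mathcal T$ is finite, bijectivity can be checked on rational points. Cellular sections are periodic analogues of the tight subdivisions of Billera–Sturmfels [BS].

**Theorem 2.6.** *The map $\mathcal T\mapsto\overline P(\mathcal T):=M_{\mathcal T}/T_V$ is a bijection from cellular sections to fine compactified Picard varieties. The completion of $\overline P(\mathcal T)$ is the Mumford model of $\rho(\mathcal T)$.*

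*Proof.* Let $\mathcal T$ be a cellular section. Since $\rho$ is injective on its open cells, $N(c)\cap N_{V,\mathbb R}=0$ at each of its rational points. By Lemma 2.2, all sheaves in $M_{\mathcal T}$ are simple. So $\overline P(\mathcal T)$ is a quasi-compact open subspace of $\mathcal P$. By (2.1), every $L\in A(\overline K)$ has exactly one extension in it. It is proper by Lemma 1.5.

Conversely, let $U$ be a fine compactified Picard variety. Then $U_K=A$. The set of $g\in G_k$ with $gU_k\subset U_k$ is open, because $U_k$ is proper. It contains the identity and is closed under products, so it is all of $G_k$. (For curves this invariance is proved in [PT].)

By Theorem 1.4, the preimage of $U$ in $M$ is $M_{\mathcal T}$ for a unique finite subcomplex $\mathcal T$. By properness and (2.1), $\mathcal T$ is a cellular section.

Finally, $U$ is a complete model of $G_A$, whose stabilizers are the images of those of $M_{\mathcal T}$. So the images of the cells of $\mathcal T$ are adapted for $U$, and Theorem 1.4 gives the last claim. ∎

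We use the following standard facts on Gieseker semistability, valid in any characteristic [S, L1, L2].

- Semistability is an open condition.
- Semistable limits exist after a finite extension of $K$.
- Pure sheaves with fixed Hilbert polynomial are bounded if the slopes of their pure quotients are bounded below.

The next proof adapts the quasistability of Esteves [E] and Langton's elementary modifications.

**Theorem 2.7.** *Cellular sections exist. The complex $\mathcal C$ is locally finite and covers $N_{\mathbb R}$.*

*Proof.* Write $p$ for the reduced Hilbert polynomial, and fix $v_0\in V$. Call $I$ *quasistable* if $p(I_Y)\geq p(I)$ for all $\emptyset\neq Y\subsetneq X$, with strict inequality when $X_{v_0}\subset Y$.

The weak inequalities define semistability. Inside the semistable locus, the non-quasistable sheaves are those having a quotient of smaller multiplicity, with the same reduced polynomial, that is non-zero at $x_{v_0}$. This condition is closed, by properness of Quot schemes. So the semistable and quasistable loci of $M$ are invariant quasi-compact open subspaces, and they define finite subcomplexes.

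By (2.1), the quasistable subcomplex is a cellular section once we show that each $L\in A(\overline K)$ has a unique quasistable extension up to isomorphism.

*Existence.* Take a semistable extension $F$ over some $R'$, with special fibre $I$. Suppose that $p(I_Y)=p(I)$ with $X_{v_0}\subset Y\subsetneq X$. The special fibre of $F(Y^c)\cong\ker(F\to I_Y)$ is an extension of $\ker(I\to I_Y)$ by $I_Y$, so it is semistable.

Repeating this gives strictly increasing extensions that agree along $X_{v_0}$. They are therefore pairwise non-isomorphic. Their tropicalizations lie in a closed discrete subset of a fibre of $\rho$, and also in the compact support of the semistable subcomplex. So the process ends, at a quasistable extension.

*Uniqueness.* Let $F$ and $F'$ be quasistable extensions, with special fibres $I$ and $I'$. Rescale so that $F\subset F'$, with generic equality exactly along a non-empty union of components $Y$. Suppose that $Y\neq X$.

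The image of $I\to I'$ is $I_Y$, so $p(I)\leq p(I_Y)\leq p(I')=p(I)$. Hence $X_{v_0}\not\subset Y$. The cokernel has reduced polynomial $p(I')$, and it surjects onto $I'_{Y^c}$ with kernel of smaller dimension. Hence $p(I'_{Y^c})\leq p(I')$, and $X_{v_0}\not\subset Y^c$. This is a contradiction.

*Local finiteness.* Every point of $\operatorname{Trop}(P)$ differs from a point of the quasistable section by a unique $a\in\mathbb R^V/\mathbb R$. The open sets $\{\max a_v-\min a_v<d\}$, for $d\in\mathbb N$, exhaust $\operatorname{Trop}(P)$. We show that each of them meets finitely many cells.

A rational point of this set is represented by an extension $F'$ with $F\subset F'\subset t^{-d}F$, where $F$ is quasistable. After replacing $H$ by a power, choose sections $\theta_v$ of $H$ that vanish on $X_v^c$ but not identically on $X_v$. Choose $\kappa_v\in K'^*$ such that $\kappa_vF=F'$ at the generic point of $X_v$.

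Multiplication by $\kappa_v\theta_v^{d+1}$ maps $F\otimes H^{-d-1}$ into $F'$. These maps give a generically surjective homomorphism
$$(I\otimes H^{-d-1})^{\oplus V}\longrightarrow I'.$$
Since $I$ is semistable, the slopes of the pure quotients of $I'$ are bounded below in terms of $d$. So these sheaves $I'$ lie in a quasi-compact open subspace of $M$, which meets finitely many orbits.

The union of the cells is therefore closed. It contains $N_{\mathbb Q}$, so it is $N_{\mathbb R}$. ∎

**Corollary 2.8.** *The normalization of the closure of $A$ in the moduli space of semistable sheaves on $\mathcal X/R$ is a projective model whose completion is a Mumford model.*

*Proof.* The moduli space is projective and its formation commutes with flat base change [L2]. So $G_A$ acts on the normalized closure. The special fibre maps to polystable torsion-free sheaves of rank 1, so the stabilizers are affine as in Proposition 2.4. Now apply Theorem 1.4. ∎

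### 2.4. Semistable degenerations

From now on $\mathcal X$ is semistable. The simplices of $\Sigma$ are the connected components of the intersections of the $X_v$. An oriented edge $e$ goes from $e^-$ to $e^+$, and $(\delta f)_e=f(e^+)-f(e^-)$. Put
$$w_e=H^{n-1}\cdot D_e,\qquad(\partial c)_v=\sum_{e^-=v}w_ec_e .$$
A cocycle $c$ is *harmonic* if $\partial c=0$.

For $c\in Z^1(\Sigma,\mathbb Q)$, let $\Gamma_c$ be the spanning subgraph formed by the edges with $c_e\in\mathbb Z$. On the vertices of each simplex, being joined in $\Gamma_c$ is an equivalence relation. Let $X_c\to X$ be the partial normalization that separates the equivalence classes.

**Theorem 2.9.**

1. *We have $N=Z^1(\Sigma,\mathbb Z)$ and $N_V=B^1(\Sigma,\mathbb Z)$.*
2. *The orbit $O(c)$ contains the push-forward $I_c$ of a line bundle on $X_c$, with*
$$(I_c)_{X_v}\cong\mathcal O_{X_v}\Big(\sum_{e^-=v}\lfloor c_e\rfloor D_e\Big).\tag{2.2}$$
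*The sheaf $I_c$ is maximal Cohen–Macaulay, and it is simple if and only if $\Gamma_c$ is connected.*
3. *The cells of $\mathcal C$ are those of the arrangement $\{c_e=j\}$, where $e$ is an edge and $j\in\mathbb Z$.*
4. *The space $\Lambda_{\mathbb R}$ is the space of harmonic cocycles. Moreover $\Lambda\subset\{c\in N:I_c\in\operatorname{Pic}^0(X)\}$, with equality if $\operatorname{char}k=0$.*

*Proof.* (1) Let $T_\Sigma=Z^1(\Sigma,\mathbb Z)\otimes\mathbb G_m$. A multiplicative cocycle $\lambda\in T_\Sigma(K')$ defines a $K'^*$-torsor on the Zariski space $X$. Its sections over an open set are the families $(b_v)$, indexed by the components meeting that set, with $b_{e^+}=\lambda_eb_{e^-}$ whenever $D_e$ meets it.

To a local section $b$ we attach the fractional ideal
$$\{f\in\mathcal O_{\mathcal X_{R'}}[1/t]:\operatorname{val}_v(f)+\operatorname{val}(b_v)\geq0\text{ for all }v\},$$
where $\operatorname{val}_v$ is the valuation along $X_v$, normalized by $\operatorname{val}_v(t)=1$. These ideals glue on the formal completion through multiplication by constants. By Grothendieck's existence theorem they define a flat sheaf $F_\lambda$ on $\mathcal X_{R'}$, with torsion-free special fibre. The sections with $b_v=1$ give it a frame.

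The rigid generic fibres of the $F_\lambda$ are glued by the universal cocycle, so they form an analytic family over $T_\Sigma^{\rm an}$. By relative GAGA they define a homomorphism $T_\Sigma^{\rm an}\to P^{\rm an}$. By Fact 1.1 it lifts to a homomorphism $\iota:T_\Sigma\to T$.

The composite $T_{\Sigma,k}\to T_k\to\operatorname{Pic}^\square_k$ glues the trivial bundles on the $X_v$ along a cocycle. It is a monomorphism, because the frame determines the trivializations. Its image is the reduced identity component of the kernel of restriction to $\prod_v\operatorname{Pic}_{X_v}$.

This kernel contains the image of $T_k$, since the $X_v$ are smooth and projective. By Lemma 2.3, $\dim T\leq\dim T_\Sigma$, so $\iota$ is an isomorphism. Coboundaries correspond to changes of frame.

(2) Choose $m$ with $mc$ integral, and take $R'=R[t^{1/m}]$ and $\lambda=t^c$. Then $F_\lambda$ tropicalizes to $c$. Let $I_c$ be its special fibre.

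Locally write $b_v=t^{a_v}$, with $a_v\in\frac1m\mathbb Z$. As an $\mathcal O_{\mathcal X}$-module, the fractional ideal above is
$$\bigoplus_{j=0}^{m-1}t^{j/m}\,\mathcal O_{\mathcal X}\Big(\sum_v\big\lfloor a_v+\tfrac jm\big\rfloor X_v\Big).$$
Reducing modulo $t^{1/m}$, we get locally
$$I_c\cong\bigoplus_{j=0}^{m-1}\mathcal O_{\mathcal X}\Big(\sum_v\big\lfloor a_v+\tfrac jm\big\rfloor X_v\Big)\Big|_{Y_j},\qquad Y_j=\bigcup_{a_v+j/m\in\mathbb Z}X_v .$$
The $Y_j$ are Cartier divisors in a regular scheme, and locally $X_c=\coprod_jY_j$. So $I_c$ is a line bundle on $X_c$, and it is maximal Cohen–Macaulay. Its endomorphism ring is $H^0(\mathcal O_{X_c})$, which gives the criterion for simplicity.

The section with $a_v=0$ is defined along all of $X_v$. Using it gives (2.2).

(3) An element $\kappa\in T_\Sigma(k)$ fixes the framed sheaf $I_c$ exactly when its framed line bundle becomes trivial on $X_c$. This means that $\kappa_e=1$ for all edges of $\Gamma_c$. Hence
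$$N(c)=\{u\in Z^1(\Sigma,\mathbb R):u_e=0\text{ for all }e\in\Gamma_c\}.$$
The cells of the arrangement are bounded, and this formula says that they are adapted.

(4) If $c\in\Lambda$, then $F_{t^c}\in G(R)$, so $I_c\in\operatorname{Pic}^0(X)$. If $\operatorname{char}k=0$ the converse holds, because $G$ is then the identity component of the closure of $P$ and $G_k=G_0$.

Taking degrees in (2.2) gives $\partial\Lambda=0$. By the maximum principle, $\partial$ is injective on $B^1(\Sigma,\mathbb R)$. Since $\Lambda_{\mathbb R}$ is a complement to this subspace, it equals $\ker\partial$. ∎

The construction shows that $I_{c+u}=I_c\otimes I_u$ for integral $u$. It also shows that translation by an integral coboundary $\delta f$ is the twist by $\mathcal O_{\mathcal X}(\sum f_vX_v)$.

**Corollary 2.10.** *The smooth locus of $\overline P(\mathcal T)$ over $R$ is its locus of line bundles. It is the Néron model of $A$, with component group $H^1(\Sigma,\mathbb Z)/\Lambda$. There are finitely many cellular sections up to translation by $B^1(\Sigma,\mathbb Z)$.*

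*Proof.* The sheaf $I_c$ is invertible exactly when $c$ is integral, and then $c$ is a vertex. So the locus $U^\circ$ of line bundles is covered by translates of $G_A$, one for each integral point of $\mathcal T$. In particular it is smooth.

Every point of $A(K)$ extends to an $R$-point of $\overline P(\mathcal T)$. This point lifts to $M(R)$, so it has integral tropicalization and lies in $U^\circ$. Smooth $k$-points lift to $R$-points, so $U^\circ$ is the whole smooth locus.

Both $U^\circ$ and the Néron model are the union of the translates of $G_A$ indexed by $A(K)/G_A(R)=H^1(\Sigma,\mathbb Z)/\Lambda$. Hence the canonical map between them is an isomorphism.

There are finitely many cells modulo $B^1(\Sigma,\mathbb Z)+\Lambda$. So the volumes of the projections of the maximal cells of sections are bounded below. A section therefore has a bounded number of cells. It is connected, and after a translation it contains $0$. Only finitely many subcomplexes have these properties. ∎

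**Proposition 2.11.** *Suppose that $\operatorname{char}k=0$ and that $H_1(\Sigma,\mathbb Z)$ is torsion-free. Then every fine compactified Picard variety is the normalization of a unique proper open subspace of the closure of $A$ in $\operatorname{Simp}$.*

*Proof.* It suffices to show that invariant open subspaces of $\mathcal P$ are unions of fibres of the normalization map. So suppose that $I_{c'}\cong I_c\otimes L$ with $L\in\operatorname{Pic}^0(X)$. We show that $c$ and $c'$ lie in the same open cell modulo $\Lambda$.

We have $\Gamma_c=\Gamma_{c'}$, so $u_e=\lfloor c'_e\rfloor-\lfloor c_e\rfloor$ is antisymmetric. By (2.2), the divisor $B_v=\sum_{e^-=v}u_eD_e$ is numerically trivial on $X_v$. The triple point formula gives
$$(B_{e^+}-B_{e^-})|_{D_e}\sim\sum_{\tau\supset e}(\delta u)_\tau D_\tau ,$$
where $\tau$ runs over the triangles containing $e$, oriented by $e$, and $D_\tau$ is the corresponding stratum. Take degrees, multiply by $u_e$ and sum over the edges. This gives $\sum_\tau(\delta u)_\tau^2\deg D_\tau=0$, so $u$ is a cocycle.

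Now $c+u$ and $c'$ lie in the same open cell. Hence $I_c\otimes I_u\cong I_c\otimes L'$ for some $L'\in\operatorname{Pic}^0(X)$. So $I_u\otimes L'^{-1}$ is trivial on every component, and it comes from $H^1(\Sigma,k^*)$. This group is a torus by assumption. Thus $I_u\in\operatorname{Pic}^0(X)$, and $u\in\Lambda$. ∎

### 2.5. V-stability conditions and examples

Take $H$ very ample, and let $\mathcal Y\subset\mathcal X$ be cut out by $n-1$ hyperplanes with general reduction. It is a regular smoothing of a nodal curve $C$. This curve has one smooth component $C_v$ in each $X_v$, and $w_e$ nodes on each $D_e$.

A *general V-stability condition* of degree $0$ on $C$ assigns an integer $\mathfrak n_Y$ to each subcurve $Y$ such that $Y$ and $Y^c$ are non-empty and connected. It must satisfy
$$\mathfrak n_Y+\mathfrak n_{Y^c}=1-|Y\cap Y^c|,\qquad \mathfrak n_{Y\cup Z}-\mathfrak n_Y-\mathfrak n_Z-|Y\cap Z|\in\{-1,0\},$$
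the second whenever $Y$ and $Z$ have no common component and all terms are defined.

By [V, Thms. B and D], the inequalities $\deg I_Y\geq\mathfrak n_Y$ define a space $\overline J_{\mathcal Y}(\mathfrak n)$ of simple sheaves that is open and proper over $R$. The condition is *classical* if $\mathfrak n_Y=\lceil\phi_Y-\frac12|Y\cap Y^c|\rceil$ for a general $\phi\in\mathbb R^V$ of sum zero. In that case $\overline J_{\mathcal Y}(\mathfrak n)$ is projective [E].

**Proposition 2.12.** *The sheaves whose restriction to $\mathcal Y$ lies in $\overline J_{\mathcal Y}(\mathfrak n)$ form a fine compactified Picard variety $\overline P(\mathfrak n)$. It is finite over $\overline J_{\mathcal Y}(\mathfrak n)$, hence projective if $\mathfrak n$ is classical.*

*Proof.* By Theorem 2.9(2), the universal sheaf over $M$ restricts to a flat family of torsion-free rank-1 sheaves on $\mathcal Y$. So our condition defines an invariant open subspace of $M$, hence a subcomplex $\mathcal T$.

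By (2.2), the multidegree of $I_c|_C$ differs from $\partial c$ by a bounded amount. So $\partial$ is bounded on $\mathcal T$, and $\mathcal T$ is finite by Theorem 2.9(4).

Restriction is a map of $\mathbb Z^V$-torsors from the extensions of $L$ to those of $L|_{\mathcal Y}$. So it is bijective, and $\mathcal T$ is a cellular section by (2.1).

For finiteness, it suffices to show that restriction is quasi-finite on each orbit of the special fibre. Suppose that a smooth connected subgroup of $G_k$ fixes $I_c|_C$. It maps trivially to each $\operatorname{Pic}^0(C_v)$. Since $\operatorname{Pic}^0(X_v)\to\operatorname{Pic}^0(C_v)$ has finite kernel, the subgroup lies in $T_\Sigma$. Its cocycles restrict to coboundaries on $\Gamma_c$, so it fixes $I_c$. ∎

Both examples come from the following construction. Let $\mathcal E$ be the minimal regular model of a Tate curve whose special fibre is a cycle of $r\geq3$ lines. Let $\mathcal Q$ be a semistable model of $\mathbb P^1_K$ with a prescribed dual tree.

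Blow up the components of the special fibre of $\mathcal E\times_R\mathcal Q$ one after another. This gives a small resolution of each singular point $x_1x_2=y_1y_2=t$, so the result $\mathcal X$ is projective and semistable. Here $A=\mathcal E_K$.

The 1-skeleton of $\Sigma$ is the product of the cycle and the tree, with one diagonal added in each square. We write its vertices as $(i,j)$, where $i\in\mathbb Z/r$ is the *column*. Let $p_i$ be the cocycle equal to $1$ on the edges from column $i$ to column $i+1$, and to $0$ on edges not joining these two columns. Each $p_i$ represents the generator of $H^1(\Sigma,\mathbb Z)=\mathbb Z$.

The primitive cocycle $\omega=\sum p_i$ is harmonic, since its divisors (2.2) are pulled back from divisors of degree zero on the lines of $\mathcal E$. Its class is $r$, and the component group has order $r$. Hence $\Lambda=\mathbb Z\omega$.

**Example 2.13** (Failure of Schur's lemma). Take $r=4$, and let the tree be the path $0-1-2$. Put $y=(2,1)$ and $W=\{(1,0),(2,0),(3,0)\}$. Define
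$$z_1=p_0-\delta1_W,\qquad z_2=p_3+\delta1_{W\cup\{y\}},\qquad z_3=p_1-\delta1_y,\qquad z_4=p_2 .$$

Each $z_i$ takes values in $\{0,\pm1\}$, and its zero edges form a connected spanning subgraph. To see this, note that the zero edges of $p_i$ form the grid obtained by cutting the cylinder between columns $i$ and $i+1$. The coboundary term detaches the connected set $W$, $W\cup\{y\}$ or $\{y\}$ from this grid and attaches it on the other side of the cut. What remains of the grid is connected in each case.

It follows that $[c,c+z_i]$ is a cell of $\mathcal C$ for every integral $c$. Each $z_i$ has class $1$, and $\sum z_i=\omega$. So the path
$$0,\quad z_1,\quad z_1+z_2,\quad z_1+z_2+z_3,\quad\omega$$
defines a cellular section $\mathcal T$.

The variety $\overline P(\mathcal T)$ contains $I=\mathcal O_X$ and the line bundle $I'=I_{z_1+z_2}$. The cocycle $z_1+z_2=p_0+p_3+\delta1_y$ equals $-1$ on every edge leaving $y$. By (2.2),
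$$I'|_{X_y}\cong\mathcal O_{X_y}\Big(-\sum_{e^-=y}D_e\Big),$$
which is the ideal of $X_y^c$ in $X$. Hence $I'\not\cong I$, and there is a non-zero homomorphism $I'\to I$.

No $\overline P(\mathfrak n)$ contains both sheaves. For $Y=C_y$ they would give $\mathfrak n_Y\leq-|Y\cap Y^c|$ and $\mathfrak n_{Y^c}\leq0$, contradicting the first axiom.

**Example 2.14** (Multiple components). Fix $m\geq2$ and take $r=m+1$. Let the tree be the star with centre $*$ and leaves indexed by $\mathbb Z/r$. Consider the edges
$$(i,j)-(i+1,j)\ \text{ for leaves }j\neq i+1,\qquad (i,i+1)-(i,*)-(i,i).$$
They form $m$ strands, which are permuted cyclically after one turn. So they form a single cycle that passes through every vertex and has winding number $m$.

Remove one edge to obtain a spanning tree. Let $c$ be the cocycle of class $1/m$ that vanishes on this tree. Its value on the removed edge is $\pm1$. So $\Gamma_c$ contains the whole cycle, $c$ is a vertex of $\mathcal C$, and $I_c$ is simple.

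Put $J=I_c|_C$. Let $\phi_v$ be $\deg J_{C_v}$ plus half the number of nodes on $C_v$ at which $J$ is not free. Then
$$\deg J_Y-\phi_Y+\tfrac12|Y\cap Y^c|$$
is half the number of nodes in $Y\cap Y^c$ at which $J$ is free. This is positive for every non-trivial subcurve $Y$, since $\Gamma_c$ is connected. A small general perturbation of $\phi$ therefore gives a projective $\overline P(\mathfrak n)$ containing $I_c$.

By Theorem 2.6, $\overline P(\mathfrak n)$ has a formal chart attached to the vertex $1/m$. This chart is the completion of
$$\operatorname{Spec}R[\chi,u^{\pm1}]/(t-u\chi^m),$$
whose special fibre has multiplicity $m$.

## References

[A] V. Alexeev, *Complete moduli in the presence of semiabelian group action*, Ann. of Math. 155 (2002).

[AHR] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).

[AK] A. Altman, S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. 35 (1980); part II, Amer. J. Math. 101 (1979).

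[B] B. Bhatt, *Algebraization and Tannaka duality*, Camb. J. Math. 4 (2016).

[BS] L. Billera, B. Sturmfels, *Fiber polytopes*, Ann. of Math. 135 (1992).

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[BX] S. Bosch, X. Xarles, *Component groups of Néron models via rigid uniformization*, Math. Ann. 306 (1996).

[Ca] L. Caporaso, *A compactification of the universal Picard variety over the moduli space of stable curves*, J. Amer. Math. Soc. 7 (1994).

[Ch] A. Chowdhury, *Compactifying the relative Picard functor over degenerations of varieties*, arXiv:1608.07737.

[CPS] K. Christ, S. Payne, T. Shen, *Compactified Jacobians as Mumford models*, arXiv:1912.03653.

[CLO] B. Conrad, M. Lieblich, M. Olsson, *Nagata compactification for algebraic spaces*, J. Inst. Math. Jussieu 11 (2012).

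[E] E. Esteves, *Compactifying the relative Jacobian over families of reduced curves*, Trans. Amer. Math. Soc. 353 (2001).

[FPV1] M. Fava, N. Pagani, F. Viviani, *A complete theory of smoothable compactified Jacobians of nodal curves*, arXiv preprint, 2024.

[FPV2] M. Fava, N. Pagani, F. Viviani, *A complete classification of modular compactifications of the universal Jacobian*, arXiv:2603.05455.

[FM] J. Feusi, S. Molcho, *Birational classification of orbifold compactified Jacobians*, arXiv:2605.03835.

[HL] U. Hartl, W. Lütkebohmert, *On rigid-analytic Picard varieties*, J. Reine Angew. Math. 528 (2000).

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, 1973.

[L1] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

[L2] A. Langer, *Moduli spaces of sheaves in mixed characteristic*, Duke Math. J. 124 (2004).

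[MW] S. Molcho, J. Wise, *The logarithmic Picard group and its tropicalization*, Compos. Math. 158 (2022).

[M] D. Mumford, *An analytic construction of degenerating abelian varieties over complete rings*, Compos. Math. 24 (1972).

[OS] T. Oda, C. S. Seshadri, *Compactifications of the generalized Jacobian variety*, Trans. Amer. Math. Soc. 253 (1979).

[PT] N. Pagani, O. Tommasi, *Stability conditions for line bundles on nodal curves*, Forum Math. Sigma 12 (2024).

[SGA6] P. Berthelot, A. Grothendieck, L. Illusie, *Théorie des intersections et théorème de Riemann–Roch*, Lecture Notes in Math. 225, 1971.

[S] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).

[T] C. Traverso, *Seminormality and Picard group*, Ann. Scuola Norm. Sup. Pisa 24 (1970).

[V] F. Viviani, *On the classification of fine compactified Jacobians of nodal curves*, arXiv preprint, 2023.
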